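\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsfonts}
\usepackage[margin=1.1in]{geometry}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\complex}{\mathbb{C}}
\newcommand{\integers}{\mathbb{Z}}
\newcommand{\uhp}{\mathbb{H}}
\newcommand{\classS}{\mathcal{S}}
\newcommand{\classB}{\mathcal{B}}
\newcommand{\Julia}{\mathcal{J}}
\newcommand{\Fatou}{\mathcal{F}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Speiser class Julia sets of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that each $d\in(1,2]$ is the Hausdorff dimension of the Julia
set of an entire function with two singular values. Neither the range
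nor the number of singular values can be improved, and a single family
$\lambda h$, $0<\lambda\leq1$, runs through all of these dimensions.
The dimensions of the escaping set and of the rest of the Julia set can
be prescribed independently. This answers questions of Albrecht and
Bishop, who found Speiser class examples with dimension near one.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

Let $f$ be a transcendental entire function. The Julia set $\Julia(f)$
consists of the points near which the iterates $f^n$ fail to be a normal
family, the Fatou set $\Fatou(f)$ is the rest of the plane, and the
escaping set $I(f)$ consists of the points whose orbits tend to $\infty$.
We write $\dim$ for Hausdorff dimension. A theorem of Baker \cite{Baker}
gives $\dim\Julia(f)\geq1$, and every value in $[1,2]$ is known to occur.
Exponential maps have dimension $2$ (Misiurewicz \cite{Mis}, McMullen
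\cite{McM}), the intermediate values are due to Stallard \cite{St4}, and
the value $1$ is due to Bishop \cite{Bishop1}.

Let $S(f)$ be the closure of the set of critical values and finite
asymptotic values of $f$. The function belongs to the Eremenko-Lyubich
class $\classB$ if $S(f)$ is bounded, and to the Speiser class $\classS$
if $S(f)$ is finite. It is of \emph{disjoint type} if $S(f)$ is a compact
subset of the immediate basin of an attracting fixed point. Stallard's
examples lie in $\classB$, and she proved that dimension $1$ is impossible
there \cite{St2}. So for $\classB$ the set of dimensions is $(1,2]$.
The first examples in $\classS$ with dimension below $2$ were built by
Albrecht and Bishop \cite{AB}, who used functions with three singular
values to prove that the infimum over $\classS$ is $1$. They asked whether
every value in $(1,2]$ occurs, and whether two singular values suffice.
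Both answers are yes.

\begin{thm}\label{main}
For every $d\in(1,2]$ there is an entire function $f$ of disjoint type,
with exactly two singular values, such that $\dim\Julia(f)=d$. Hence
$\{\dim\Julia(f):f\in\classS\}=(1,2]$.
\end{thm}

The number two is optimal. A transcendental entire function with one
singular value is conjugate to an exponential map, so its Julia set has
dimension $2$.

We will prove a more precise statement, which also accounts for the
escaping set and the rate of growth. With $M(r,f)=\max_{|z|=r}|f(z)|$, put
\[
q(f)=\limsup_{r\to\infty}\frac{\log\log\log M(r,f)}{\log\log r}.
\]
The following restrictions hold for every $f\in\classB$.
\begin{enumerate}
\item[(a)] $I(f)\subset\Julia(f)$ (Eremenko and Lyubich \cite{EL}).
\item[(b)] $q(f)\in[1,\infty]$ and $\dim I(f)\geq1+1/q(f)$. For finite
$q(f)$ this is due to Bergweiler, Karpi\'nska and Stallard
\cite[Theorem 1.2]{BKS}. For $q(f)=\infty$ it holds because $I(f)$
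contains a non-trivial continuum \cite{RipS}.
\item[(c)] $\dim(\Julia(f)\setminus I(f))>1$ (Bara\'nski, Karpi\'nska
and Zdunik \cite{BKZ}).
\end{enumerate}

\begin{thm}\label{family}
For each $q\in[1,\infty]$ there is an entire function $h$ with
$S(h)=\{0,1\}$ and $q(h)=q$ such that the maps $f_\lambda=\lambda h$ have
the following properties.
\begin{enumerate}
\item $f_\lambda$ is of disjoint type for $0<\lambda<1$.
\item $\dim I(f_\lambda)=1+1/q$ for $0<\lambda\leq1$.
\item The function $d(\lambda)=\dim(\Julia(f_\lambda)\setminus I(f_\lambda))$
is continuous on $(0,1]$, tends to $1$ as $\lambda\to0$, and has $d(1)=2$.
\end{enumerate}
\end{thm}

For $q=\infty$ this gives one family whose Julia sets take every
dimension in $(1,2]$. It also shows that two singular values are enough
to realize each of the following ranges, which (a)--(c) show to be the
largest possible even in $\classB$.

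\begin{cor}\label{pairs}
Let $f$ range over the transcendental entire functions with exactly two
singular values.
\begin{enumerate}
\item The pair $(\dim I(f),\dim(\Julia(f)\setminus I(f)))$ takes exactly
the values in $[1,2]\times(1,2]$. Thus $(\dim I(f),\dim\Julia(f))$ takes
exactly the values $(d',d)$ with $1\leq d'\leq d\leq2$ and $d>1$.
\item Subject to $q(f)=q$, the number $\dim\Julia(f)$ takes exactly the
values in $[1+1/q,2]\cap(1,2]$.
\end{enumerate}
\end{cor}

The closest earlier work, besides \cite{AB}, is a recent paper of Fu and
Su \cite{FS}. They realize every value in $[1,2]$ as $\dim I(f)$ with
$S(f)\subset\{-1,0,1\}$, and they show that (b) is sharp in $\classS$.
(For $\classB$, see Rempe and Stallard \cite{RemS}.) Part (2) of Theorem
\ref{family} is therefore essentially their result, obtained here by a
different construction. Their theorem concerns the escaping set only; the
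new points are part (3) and the resulting control of the Julia set.
For \emph{meromorphic} functions with three singular values on the sphere,
Bergweiler and Cui \cite{BC1}, \cite{BC2} have prescribed the dimensions
of both the Julia set and the escaping set.

Albrecht and Bishop also asked about the space $M_f$ of entire functions
$g$ that are quasiconformally equivalent to $f\in\classS$, meaning that
$g\circ\beta=\alpha\circ f$ for quasiconformal maps $\alpha,\beta$ of the
plane. Can the dimension of the Julia set vary on $M_f$? Is its supremum
always $2$? Theorem \ref{family} shows that it can vary, and a separate
short argument settles the second question.

\begin{thm}\label{whole}
For every $f\in\classS$ there is a $g\in M_f$ with $\Julia(g)=\complex$.
\end{thm}

Here is the idea behind Theorem \ref{family}. We build $h$ so that the set
where it is not small is thin: for every $\epsilon>0$ and $p<q-1$,
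\begin{equation}\label{thin}
\arg z\to0\quad\text{and}\quad \arg z=O((\log|z|)^{-p})
\qquad\text{as $z\to\infty$ with $|h(z)|\geq\epsilon$.}
\end{equation}
We also arrange that
\begin{equation}\label{series}
\sum_{h(z)=2}|zh'(z)|^{-t}<\infty\qquad\text{for every $t>1$.}
\end{equation}
These two estimates give all the upper bounds on dimension. In addition,
$h$ has critical points of very high multiplicity over the value $1$, and
we normalize so that $1$ is a repelling fixed point of $h$. This forces
$d(\lambda)\to2$ as $\lambda\to1$, and the intermediate value theorem
supplies the remaining dimensions.

We write $A=O(B)$ if $|A|\leq CB$ for a constant $C$, and $A\simeq B$ if
both $A=O(B)$ and $B=O(A)$. Constants may depend on $q$ and on exponents
that have been fixed, and $C$ may change from line to line. The upper
half-plane is $\uhp$, and $D(z,r)$ is an open disk. Standard facts about
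quasiconformal maps can be found in \cite{LV}.

\section{Constant multiplicity versus growing multiplicity}\label{sketch}

This section is motivation only. For odd $m\geq3$, the function
$1+(e^\zeta-1)^m$ has one critical value, $1$, and one asymptotic value,
$0$. Far to the left it behaves like $me^\zeta$, and far to the right like
$e^{m\zeta}$. So across a horizontal strip of width $2\pi$, one turn around
$0$ is converted into $m$ turns around $\infty$. In \cite{AB} and \cite{FS}
the corresponding conversion is done by attaching finely subdivided slits
to a graph and applying Bishop's folding theorem \cite{Fold}. The explicit
formula lets us dispense with folding.

We use a different exponent $m_k$ on the $k$-th strip and glue the strips
together. Gluing functions of $e^\zeta$ along horizontal lines is a
technique used by Bergweiler and Eremenko \cite{BE}, with other building
blocks. Our $m_k$ grow faster than any power of $k$, so uniformization
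squeezes the right half of the surface into a narrow region around the
positive axis. This gives (\ref{thin}). On the other hand, the $k$-th strip
has relative width about $1/k$, and contributes about $k^{-t}$ to
(\ref{series}) however large $m_k$ is.

Sections \ref{surface}--\ref{holder} construct the entire function, and
Sections \ref{thin sec} and \ref{series sec} prove (\ref{thin}) and
(\ref{series}). Sections \ref{normalize}--\ref{cont} contain the dynamics.
Section \ref{last} proves Theorem \ref{whole} and is independent of the rest.

\section{The surface}\label{surface}

Fix $q\in[1,\infty]$, and put
\[
\Phi(x)=x^q\log x\quad(q<\infty),\qquad \Phi(x)=\exp\sqrt{x}\quad(q=\infty).
\]
Choose a smooth even function $m:\reals\to[1,\infty)$, non-decreasing on
$[0,\infty)$, with $m=1$ on $[0,3\pi]$ and $m(\eta)=\exp\Phi(\log\eta)$ for
large $\eta$. Choose a smooth function $\ell$ on $[0,\infty)$, positive
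except at $0$, with $\ell(\eta)=\eta$ on $[0,\pi]$ and
\[
\ell(\eta)=\frac{m(\eta)}{m'(\eta)}=\frac{\eta}{\Phi'(\log\eta)}
\qquad\text{for large $\eta$.}
\]
For $k\in\integers$, let $m_k$ be the largest odd integer not exceeding
$m(2\pi k)$. Note that $m_0=m_1=1$. For $|\eta-2\pi k|\leq\pi$ put
$\kappa(\eta)=m(\eta)/m_k$; at an endpoint we use the value of $k$ under
discussion. Let $N$ be the continuous function with $N(0)=0$ that has slope
$m_k$ on this interval.

\begin{lem}\label{params}
The functions $\kappa$, $1/\kappa$, $\kappa'$, $m'/m$ and $\ell'$ are bounded.
As $\eta\to+\infty$,
\[
\kappa\to1,\quad \frac{m'}{m}\to0,\quad \ell'\to0,\quad
\frac{\ell N'}{N}\to1,\quad \frac{\log m}{\ell}\to0,\quad
\frac{\log m}{\log\eta}\to\infty .
\]
\end{lem}

\begin{proof}
As $x\to\infty$ we have $\Phi'\to\infty$, $\Phi''=o((\Phi')^2)$ and
$\Phi+\Phi'=e^{o(x)}$. Hence $\ell=\eta^{1-o(1)}$, $\log m=\eta^{o(1)}$,
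$\log m/\log\eta\to\infty$ and $\ell'=1/\Phi'-\Phi''/(\Phi')^2\to0$.
Also $m'/m=1/\ell\to0$, which gives $\kappa\to1$. Finally
$(m\ell)'=m(1+\ell')\sim N'$, so $N\sim m\ell$. The boundedness follows,
using $\kappa'=\kappa m'/m$.
\end{proof}

On the strip $S_k=\{\zeta=a+i\eta:|\eta-2\pi k|\leq\pi\}$ define
\[
H_k(\zeta)=1+(e^\zeta-1)^{m_k}=1-(1-e^\zeta)^{m_k}.
\]
On either boundary line $H_k=1-(1+e^a)^{m_k}$, which is a decreasing
diffeomorphism onto $(-\infty,0)$. Glue the top of $S_k$ to the bottom of
$S_{k+1}$ by identifying points where $H_k$ and $H_{k+1}$ agree. We get a
surface $X$ and a map $H:X\to\complex$. Near a seam $H$ is a local
homeomorphism, and we use it as a chart. Then $X$ is a Riemann surface and
$H$ is holomorphic.

To put global coordinates on $X$, let $s(\xi)=\log(1+e^\xi)$, a
diffeomorphism of $\reals$ onto $(0,\infty)$. Give the point
$a+i\eta\in S_k$ the coordinates $(\xi,\eta)$, where
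\begin{equation}\label{coords}
m_k\,s(a)=m(\eta)\,s(\xi),\qquad\text{that is,}\qquad s(a)=\kappa(\eta)s(\xi).
\end{equation}
On a seam $H=1-\exp(m(\eta)s(\xi))$ from both sides, so $(\xi,\eta)$ is a
homeomorphism of $X$ onto $\reals^2$. The reflection $\eta\mapsto-\eta$ is
anticonformal on $X$ and replaces $H$ by $\overline H$. Since
$|1-(1-u)^n|\leq(1+|u|)^n-1$, we have everywhere
\begin{equation}\label{H bound}
|H|\leq\exp(m(\eta)s(\xi))-1.
\end{equation}

\begin{lem}\label{sing}
The only critical value of $H$ is $1$, and its only finite asymptotic value
is $0$.
\end{lem}

\begin{proof}
The critical points are the points $2\pi ik\in S_k$ with $m_k>1$, and $H=1$
there. Suppose $H$ has a finite limit along a curve that leaves every
compact set. We have $H<0$ on the seams and, because $m_k$ is odd, $H>0$
on the lines $\eta=2\pi k$. If $\eta$ is unbounded on the curve, then the
curve meets both kinds of lines at arbitrarily late times, so the limit
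is $0$. If $\eta$ is bounded, then $\xi\to+\infty$ or $\xi\to-\infty$. In the
first case $H\to\infty$, and in the second $H\to0$.
\end{proof}

\begin{lem}\label{chart}
Fix $L\geq0$. On $\{\xi\leq L\}$, the derivative of
$(\xi,\eta)\mapsto(a,\eta)$ and its inverse are bounded, and they tend to
the identity as $\eta\to\infty$, uniformly in $\xi$.
\end{lem}

\begin{proof}
Write $x=s(\xi)$. Differentiating (\ref{coords}) and using $s'=1-e^{-s}$ gives
\[
a_\xi=\kappa\,\frac{1-e^{-x}}{1-e^{-\kappa x}},\qquad
a_\eta=\frac{m'}{m}\cdot\frac{\kappa x}{1-e^{-\kappa x}}.
\]
By concavity of $1-e^{-x}$, the number $a_\xi$ lies between $1$ and $\kappa$.
Also $|a_\eta|\leq|m'/m|(1+\kappa x)$. Now apply Lemma \ref{params}.
\end{proof}

\section{Mapping the surface to the plane}\label{flatten}

We define a map $\omega=\rho+i\sigma$ on the upper half $X^+=\{\eta\geq0\}$
of $X$. For $\xi\leq0$ put
\begin{equation}\label{left}
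\rho=\eta,\qquad \sigma=\frac\pi2\ell(\eta)-\xi .
\end{equation}
For $\xi\geq0$ put
\begin{equation}\label{right}
W=m(\eta)\xi+iN(\eta),\qquad \rho=N^{-1}(|W|),\qquad \sigma=\ell(\rho)\arg W,
\end{equation}
with $\omega=0$ when $W=0$. The formulas agree when $\xi=0$. The first is a
homeomorphism onto $\{\rho\geq0,\ \sigma\geq\frac\pi2\ell(\rho)\}$. In the
second, $W$ is a homeomorphism onto the closed first quadrant, and
$W\mapsto\omega$ maps this quadrant homeomorphically onto
$\{\rho\geq0,\ 0\leq\sigma\leq\frac\pi2\ell(\rho)\}$. Thus $\omega$ is a
homeomorphism of $X^+$ onto the closed first quadrant.

\begin{lem}\label{dilatation}
The map $\omega$ is quasiconformal, and its dilatation tends to $1$ as
$\rho\to\infty$, uniformly in $\sigma$.
\end{lem}

\begin{proof}
The map is smooth off a locally finite union of smooth arcs. Such arcs are
removable, so it is enough to estimate derivatives. For $\xi\leq0$, the map
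(\ref{left}) is a rotation composed with a shear of size $\frac\pi2\ell'(\eta)$,
and the claim follows from Lemmas \ref{params} and \ref{chart}.

For $\xi\geq0$ we treat the two steps in (\ref{right}) separately. Since
$\log W=\log N(\rho)+i\sigma/\ell(\rho)$, the derivative of $\log W$ with
respect to $(\rho,\sigma)$ is
\[
\frac1\ell\begin{pmatrix}\ell N'/N&0\\-\ell'\arg W&1\end{pmatrix}.
\]
The entry $\ell N'/N$ equals $1$ on $(0,\pi)$ and tends to $1$ at infinity,
so it is bounded above and below. By Lemma \ref{params}, the dilatation of
$W\mapsto\omega$ is bounded and tends to $1$ as $\rho\to\infty$.

It remains to show that $W$, as a function on $X$, has bounded dilatation
tending to $1$ as $\xi+\eta\to\infty$. Its derivative with respect to
$(\xi,\eta)$ is
\[
DW=m(\eta)\begin{pmatrix}1&\xi m'/m\\0&1/\kappa\end{pmatrix}.
\]
By Lemmas \ref{params} and \ref{chart}, on each strip $0\leq\xi\leq L$ the
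dilatation is bounded and tends to $1$ as $\eta\to\infty$. For large $\xi$
we compare $W$ on $S_k$ with $w=m_ka+iN(\eta)$. This is a conformal
coordinate, since it differs from $m_k\zeta$ by a constant. By (\ref{coords}),
\[
w-W=m_k(a-\kappa\xi)
=m_k\left(\kappa\log(1+e^{-\xi})+\log(1-e^{-\kappa s(\xi)})\right).
\]
Since $\kappa$, $1/\kappa$ and $\kappa'$ are bounded, there is a $c>0$ so that
$D(w-W)=O(m(\eta)e^{-c\xi})$ for $\xi\geq1$. Also
$(DW)^{-1}=O((1+\xi)/m(\eta))$. Hence the derivative of $w$ with respect to
$W$ differs from the identity by $O((1+\xi)e^{-c\xi})$. So the dilatation of
$W$ tends to $1$ as $\xi\to\infty$, uniformly in $\eta$. Together with the
estimate on strips, this proves the claim.
\end{proof}

Put $\Psi=\omega^2$ on $X^+$. It maps the line $\eta=0$ onto $\reals$, so it
extends by reflection to a quasiconformal homeomorphism $\Psi:X\to\complex$.
By the measurable Riemann mapping theorem there is a quasiconformal map
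$\varphi$ of the plane, fixing $0$ and $1$ and commuting with conjugation,
such that $\varphi\circ\Psi$ is conformal. Note that $\varphi$ preserves $\uhp$
and is increasing on $\reals$. Define
\[
h_0=H\circ(\varphi\circ\Psi)^{-1}.
\]
By Lemma \ref{sing}, this is a transcendental entire function with
$S(h_0)=\{0,1\}$. On $S_0$ we have $H=e^\zeta$. Hence $h_0$ maps $\reals$
onto $(0,\infty)$, with $h_0'>0$ on $\reals$ and $h_0(0)=1$.

\section{A H\"older estimate for the correction map}\label{holder}

The maps $\varphi$ and $\varphi^{-1}$ are H\"older continuous in the spherical
metric. In particular,
\begin{equation}\label{logs}
\log|\varphi(z)|\simeq\log|z|\qquad\text{for large $|z|$.}
\end{equation}
Near the positive axis there is a much better estimate.

\begin{lem}\label{holder lem}
For each $\delta\in(0,1)$ there is a $C$ such that
\[
\left|\frac{\varphi(z')}{\varphi(z)}-1\right|\leq
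C\left|\frac{z'}{z}-1\right|^{1-\delta}
\]
whenever $|z|\geq C$, $|\arg z|\leq\pi/4$ and $|z'/z-1|<1/2$.
\end{lem}

\begin{proof}
The map $u\mapsto\varphi(z(1+u/2))/\varphi(z)-1$ vanishes at $0$. Since
$\varphi$ is quasisymmetric and fixes $0$, it is bounded on the unit disk
independently of $z$. The disk $D(z,|z|/2)$ lies in the right half-plane,
where $\omega^2\to\infty$ implies $\rho\to\infty$. So by Lemma
\ref{dilatation} our map is $K$-quasiconformal with $K=1/(1-\delta)$ once $|z|$
is large. Now use the quasiconformal Schwarz lemma: a $K$-quasiconformal map
$G$ of the unit disk into itself with $G(0)=0$ satisfies $|G(u)|\leq4|u|^{1/K}$.
\end{proof}

For $|\Imag\zeta|<\pi$, let $Z_k(\zeta)$ be the image under $\varphi\circ\Psi$
of the point $\zeta+2\pi ik\in S_k$. The maps $Z_k$ are conformal and have
disjoint images, these images lie in $\uhp$ for $k\geq1$, and
\begin{equation}\label{Zk}
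h_0(Z_k(\zeta))=1+(e^\zeta-1)^{m_k}.
\end{equation}

\begin{lem}\label{Z lem}
Let $\delta\in(0,1)$. For all large $k$,
\[
\left|\frac{Z_k'(\zeta)}{Z_k(\zeta)}\right|=O(k^{-1+\delta})\qquad\text{if}\quad
-\log m_k\leq\Real\zeta\leq1,\quad|\Imag\zeta|\leq\frac\pi2 .
\]
Moreover $|Z_k(0)|\leq k^C$ and $|Z_k'(0)|\geq k^{-C}$, with $C$ independent
of $k$.
\end{lem}

\begin{proof}
Since $\log Z_k$ is univalent on the strip, Koebe's distortion theorem lets
us replace $\zeta$ by the real point $b=\Real\zeta-4$. On the disk
$D=D(b+2\pi ik,1)\subset S_k$ we have $-\log m_k-5<a<-2$. So (\ref{coords})
gives $-\log m_k-C\leq\xi\leq0$ for large $k$, and $\omega$ is given on $D$ by
(\ref{left}). By Lemma \ref{chart} it is bi-Lipschitz on $D$, uniformly in $k$.
By Lemma \ref{params}, $\sigma=o(k)$ on $D$, so $\omega=2\pi k(1+o(1))$ there.
Thus $\Psi(D)$ has diameter $\simeq k$, and $\Psi=(2\pi k)^2(1+o(1))$ on $D$.
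Lemma \ref{holder lem} now gives $Z_k/Z_k(b)-1=O(k^{-1+\delta})$ on $D(b,1)$,
and Cauchy's estimate proves the first claim.

For the second claim take $b=-4$. The H\"older continuity of $\varphi^{\pm1}$
gives $|Z_k(b)|\leq k^C$ and $\diam Z_k(D(b,1))\geq k^{-C}$. By the first claim
$|Z_k(0)|\simeq|Z_k(b)|$, and by Koebe's theorem
$|Z_k'(0)|\simeq\diam Z_k(D(b,1))$.
\end{proof}

\section{Proof of (\ref{thin}): the tract is thin}\label{thin sec}

\begin{lem}\label{thin lem}
The function $h_0$ satisfies (\ref{thin}).
\end{lem}

\begin{proof}
By symmetry we may work in $X^+$. If $|H|\geq\epsilon$, then (\ref{H bound})
and $s(\xi)\leq e^\xi$ give $-\xi\leq\log m(\eta)+C$, where $C$ depends on
$\epsilon$. Whichever of (\ref{left}) and (\ref{right}) applies, it follows that
\[
\sigma\leq\frac\pi2\ell(\rho)+\log m(\rho)+C .
\]
So as $\omega\to\infty$ in this set we have $\rho\to\infty$ and, by Lemma
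\ref{params},
\[
\arg\omega=O(\ell(\rho)/\rho)=O(1/\Phi'(\log\rho)).
\]
Apply Lemma \ref{holder lem} to the points $|\omega|^2$ and $\omega^2$. Since
$\varphi(|\omega|^2)>0$, the point $z=\varphi(\omega^2)$ satisfies
\[
\arg z=O\left(\Phi'(\log\rho)^{-1+\delta}\right)
\]
for each $\delta\in(0,1)$. By (\ref{logs}), $\log\rho\simeq\log|z|$. Finally,
$\Phi'(x)\to\infty$, and for each $p'<q-1$ we have $\Phi'(x)\geq x^{p'}$ for
large $x$. Taking $p'\in(p,q-1)$ and $\delta$ small finishes the proof.
\end{proof}

\begin{lem}\label{growth}
$q(h_0)=q$.
\end{lem}

\begin{proof}
In $X^+$ we have $\eta\leq\rho$ and $m(\eta)\xi\leq N(\rho)$. So
(\ref{H bound}) gives $\log|H|\leq N(\rho)+m(\rho)$. On the ray $\eta=0$,
$\xi>0$ we have $\log H=\xi=N(\rho)$. Since $N\sim m\ell$, we have
$\log N(\rho)\sim\Phi(\log\rho)$. Using (\ref{logs}) we obtain, for large $r$,
\[
\tfrac12\Phi(C^{-1}\log r)\leq\log\log M(r,h_0)\leq2\Phi(C\log r),
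\]
and $\log\Phi(x)/\log x\to q$.
\end{proof}

\section{Proof of (\ref{series}): the sum over preimages}\label{series sec}

\begin{lem}\label{series lem}
The function $h_0$ satisfies (\ref{series}).
\end{lem}

\begin{proof}
The solutions of $H=2$ in $S_k$ are the points $\zeta_j+2\pi ik$, where
\[
\zeta_j=\log\left(2\cos\frac{\pi j}{m_k}\right)+\frac{\pi ij}{m_k},
\qquad j\in\integers,\quad|j|<\frac{m_k}{2}.
\]
The number $n_j=m_k-2|j|$ is a positive integer, and each value occurs at most
twice. We have
\[
|e^{\zeta_j}|=2\sin\frac{\pi n_j}{2m_k}\geq\frac{2n_j}{m_k},\qquad
|H_k'(\zeta_j+2\pi ik)|=m_k|e^{\zeta_j}|\geq2n_j .
\]
In particular $\zeta_j$ lies in the range covered by Lemma \ref{Z lem}. Given
$t>1$, choose $\delta>0$ with $t(1-\delta)>1$. For large $k$ and
$z=Z_k(\zeta_j)$, that lemma and (\ref{Zk}) give
\[
\frac1{|zh_0'(z)|}=\left|\frac{Z_k'(\zeta_j)}{Z_k(\zeta_j)}\right|
\frac{1}{|H_k'(\zeta_j+2\pi ik)|}=O\left(\frac{k^{-1+\delta}}{n_j}\right).
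\]
So $S_k$ contributes $O(k^{-t(1-\delta)}\sum_{n\geq1} n^{-t})$ to the series, and
this is summable in $k$. Negative $k$ are handled by symmetry. The remaining
terms are finite in number, and each is finite because $h_0(0)\neq2$.
\end{proof}

\section{The family $\lambda h$}\label{normalize}

Put $h(z)=h_0(\Lambda(z-1))$, where $\Lambda>0$. Then $S(h)=\{0,1\}$,
$q(h)=q$ and $h(1)=1$.

\begin{lem}\label{normal lem}
If $\Lambda$ is large, then $h(D(0,\frac12))\subset D(0,\frac14)$,
$h(x)<x$ for $\frac14\leq x<1$, and $\mu=h'(1)\geq8$.
\end{lem}

\begin{proof}
By Lemma \ref{thin lem}, $h_0(z)\to0$ as $z\to\infty$ in the left half-plane.
This gives the first claim, and the third holds because $h_0'(0)>0$. For the
second, choose $y_0>0$ with $h_0(-y_0)=\frac15$, let $c>0$ be the minimum of
$h_0'$ on $[-y_0,0]$, and take $\Lambda>1/c$. Put $y=\Lambda(1-x)$. If $y\leq y_0$,
then $h(x)\leq1-cy<x$. Otherwise $h(x)<\frac15<x$.
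\end{proof}

Fix such a $\Lambda$. Since $h(0)\neq2$, the affine change of variable preserves
both (\ref{thin}) and (\ref{series}). From now on we write $Z_k$ for
$1+Z_k/\Lambda$. Then (\ref{Zk}) holds with $h$ in place of $h_0$, and the bounds
on $Z_k(0)$ and $Z_k'(0)$ in Lemma \ref{Z lem} remain true with a larger $C$.

\begin{lem}\label{disjoint}
For $0<\lambda\leq1$, the set $D(0,\frac12)\cup[0,1)$ lies in the immediate basin
of an attracting fixed point of $f_\lambda=\lambda h$. If $\lambda<1$, then
$f_\lambda$ is of disjoint type.
\end{lem}

\begin{proof}
The map $f_\lambda$ sends $D(0,\frac12)$ into $D(0,\frac14)$, so this disk lies in
the basin of an attracting fixed point. On $[\frac14,1)$ we have
$0<f_\lambda(x)<x$, so an orbit starting there decreases until it enters the
disk. The set in the statement is connected, and it contains
$S(f_\lambda)=\{0,\lambda\}$ if $\lambda<1$.
\end{proof}

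\section{Covering the orbits that stay large}\label{upper}

The covering arguments in this section are of a familiar type; compare
\cite{AB}, \cite{BCW}, \cite{FS}, \cite{RemS} and \cite{UZ}. The use of integral
means to estimate sums over preimages goes back at least to Mayer and
Urba\'nski \cite{MU}. For $|v|>1$, put
\[
P_t(v)=\sum_{h(z)=v}\left|\frac{v}{zh'(z)}\right|^t .
\]

\begin{lem}\label{decay}
If $1<\tau<t$, then $P_t(v)=O((\log|v|)^{\tau-t})$ for $|v|\geq2$.
\end{lem}

\begin{proof}
Each component of $\{|h|>1\}$ omits $0$ and is the image of the right half-plane
under a conformal map $\psi_i$ with $h\circ\psi_i=\exp$; see \cite[Section 2]{EL}.
The image of $G_i=\log\psi_i$ contains no vertical segment of length $2\pi$, so
Koebe's $\frac14$-theorem gives
\begin{equation}\label{EL est}
|G_i'(u)|\leq4\pi/\Real u .
\end{equation}
By the chain rule and Koebe's distortion theorem, for $x=\Real u\geq\log2$,
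\[
P_t(e^u)=\sum_i\sum_{j\in\integers}|G_i'(u+2\pi\sqrt{-1}\,j)|^t\simeq
A_t(x):=\sum_i\int_\reals|G_i'(x+\sqrt{-1}\,y)|^t\,dy ,
\]
and likewise with $\tau$ in place of $t$. Thus $A_\tau(\log2)<\infty$ by
(\ref{series}). On the half-plane $\Real u\geq\log2$, the function $|G_i'|^\tau$
is subharmonic, continuous and bounded, so it is at most the Poisson integral
of its boundary values. Integrating along a vertical line gives
$A_\tau(x)\leq A_\tau(\log2)$. By (\ref{EL est}),
$A_t(x)\leq(4\pi/x)^{t-\tau}A_\tau(x)$, and the lemma follows.
\end{proof}

In the rest of this section, diameters are measured in the metric $|dz|/|z|$.
This does not affect Hausdorff dimension. Let $0<\lambda\leq1$ and $f=f_\lambda$.
Suppose $\diam E\leq1$, and $v\in E$ satisfies $|v|\geq e^2\lambda$. For each
logarithm $u$ of $v/\lambda$, the set $E/\lambda$ lifts into the closed disk of
radius $\diam E$ about $u$, and each $G_i$ is univalent on $D(u,2)$. So by
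Koebe's theorem $f^{-1}(E)$ is a union of sets $E'$ with
\begin{equation}\label{step}
\sum(\diam E')^t\leq C_0^t\,P_t(v/\lambda)(\diam E)^t,
\end{equation}
where $C_0$ is an absolute constant. Given $t>1$, use Lemma \ref{decay} to choose
$R_t\geq e^2$ so that $C_0^tP_t(v)\leq\frac12$ for $|v|\geq R_t$. Put
\[
Y_R=\{z:|f^n(z)|\geq R\text{ for all }n\geq0\}.
\]
If $R\geq\lambda R_t$ and $v\in E\subset Y_R$, then the sets $E'\cap Y_R$ again have
diameter at most $1$, so (\ref{step}) can be iterated. For $n\geq1$ we obtain a
cover of $Y_R\cap f^{-n}(E)$ by sets $E'$ with
\begin{equation}\label{iterate}
\sum(\diam E')^t\leq2^{1-n}C_0^t\,P_t(v/\lambda)(\diam E)^t\leq2^{-n}.
\end{equation}

\begin{lem}\label{small}
$\limsup_{\lambda\to0}d(\lambda)\leq1$.
\end{lem}

\begin{proof}
Let $t>1$, $\lambda\leq1/(2R_t)$ and $R=\frac12$. By Lemma \ref{disjoint},
$\Julia(f)\subset Y_R$. Write $Y_R$ as a union of sets $E$ of diameter at most $1$,
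only finitely many of which meet any bounded set. A non-escaping orbit in $Y_R$
visits one of them infinitely often. For a given $E$ and any $n_0$, the points
whose orbits do so lie in $\bigcup_{n\geq n_0}Y_R\cap f^{-n}(E)$. By
(\ref{iterate}), this set has a cover with $\sum(\diam E')^t\leq2^{1-n_0}$.
Letting $n_0\to\infty$ gives $d(\lambda)\leq t$.
\end{proof}

\begin{lem}\label{escaping}
$\dim I(f_\lambda)=1+1/q$ for $0<\lambda\leq1$.
\end{lem}

\begin{proof}
The lower bound is (b) from the introduction. For the upper bound we may assume
$q>1$. Let $t>1+1/q$ and $R=R_t$. Choose $p\in(0,q-1)$ and $\tau\in(1,t)$ with
$(p+1)(t-1)>\tau$. Since $|h|\geq1$ on $Y_R$, (\ref{thin}) shows that
$Y_R\cap\{j\leq\log|z|\leq j+1\}$ is a union of $O(j^p)$ sets $E$ of diameter at
most $j^{-p}$, for each $j\geq1$. Choose a point $v_E$ in each. By Lemma \ref{decay},
\[
\sum_EP_t(v_E/\lambda)(\diam E)^t
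=O\Big(\sum_j j^{p}\,j^{\tau-t}\,j^{-pt}\Big)
=O\Big(\sum_j j^{\tau-1-(p+1)(t-1)}\Big)<\infty .
\]
As $Y_R\subset f^{-n}(Y_R)$, the first inequality in (\ref{iterate}) gives covers
of $Y_R$ with $\sum(\diam E')^t=O(2^{-n})$. Hence $\dim Y_R\leq t$. Every escaping
orbit enters $Y_R$, and taking preimages under an entire function does not increase
dimension. So $\dim I(f)\leq t$.
\end{proof}

\section{The dimension tends to two}\label{two}

At $\lambda=1$ the critical value of $f_\lambda$ is a repelling fixed point. We pull
back about $m_k$ disks near this fixed point through the critical point of
multiplicity $m_k$. This produces $m_k^2$ disks of relative size about $1/m_k$, and
returning them to a fixed disk costs only a power of $k$. For the related fact that
$2\pi ie^z$, whose asymptotic value lands on a repelling fixed point, has hyperbolic
dimension $2$, see \cite[Section 8]{DR}.

\begin{lem}\label{two lem}
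$d(1)=2$, and $d(\lambda)\to2$ as $\lambda\to1$.
\end{lem}

\begin{proof}
Since $m_0=1$, the map $\gamma=Z_0\circ\log$ is a branch of $h^{-1}$ on
$\complex\setminus(-\infty,0]$. It is univalent, maps $\uhp$ into $\uhp$, and fixes
$1$ with multiplier $1/\mu$. The iterates $\gamma^n$ converge to $1$ near $1$, and
hence locally uniformly on $\uhp$ by normality. Linearizing $\gamma$ at $1$ shows
that on each compact subset of $\uhp$,
\begin{equation}\label{linear}
|\gamma^n-1|\simeq\mu^{-n},\qquad|(\gamma^n)'|\simeq\mu^{-n}.
\end{equation}

Since $m_1=1$, the point $c=Z_1(0)\in\uhp$ is a simple solution of $h=1$. Fix a disk
$B=D(c,r)$ whose closure lies in the image of $Z_1$. Then $B$ is disjoint from
$\gamma(\uhp)$, so the sets $\gamma^j(B)$, $j\geq0$, are pairwise disjoint. Fix also a
branch $\beta$ of $h^{-1}$ on a disk $D(1,r')$, with $\beta(1)=c$, with image in
$D(c,r/8)$, and with $|\beta'|\simeq1$. All constants below are independent of $k$.

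\smallskip
\textbf{Step 1 (through the critical point).} Let $k$ be large and write $m=m_k$.
For integers $m\leq j<2m$ and $0\leq l<m$, define on $B$
\[
\theta_{j,l}(z)=\log\left(1+e^{2\pi il/m}(\gamma^j(z)-1)^{1/m}\right),
\]
using principal branches; note that $\gamma^j(z)-1\in\uhp$. By (\ref{linear}),
\[
\tfrac12\mu^{-2}\leq|\gamma^j-1|^{1/m}\leq2\mu^{-1}\leq\tfrac14 .
\]
So $\theta_{j,l}$ maps $B$ into $D(0,\frac12)$, and
\[
|\theta_{j,l}'|=\frac{|\gamma^j-1|^{1/m}}{|e^{\theta_{j,l}}|}\cdot
\frac{|(\gamma^j)'|}{m\,|\gamma^j-1|}\simeq\frac1m .
\]
By (\ref{Zk}), $h\circ Z_k\circ\theta_{j,l}=\gamma^j$. Hence each $\theta_{j,l}$ is
univalent, and the images for different $j$ are disjoint. For fixed $j$ and different
$l$ they are also disjoint, because the values of $\arg(e^{\theta_{j,l}}-1)$ lie in
disjoint intervals.

\smallskip
\textbf{Step 2 (returning to $B$).} Since $Z_k$ maps into $\uhp$, Lemma \ref{Z lem}
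and Koebe's $\frac14$-theorem give $\Imag Z_k(0)\geq k^{-C}$. As $|Z_k(0)|\leq k^C$,
the set $Z_k(D(0,\frac12))$ lies within hyperbolic distance $O(\log k)$ of $i$ in
$\uhp$. Apply Koebe's distortion theorem to the univalent map $\gamma^n$ on $\uhp$,
and use (\ref{linear}) at the point $i$. On this set we get, for all $n$,
\[
|\gamma^n-1|\leq k^C\mu^{-n},\qquad|(\gamma^n)'|\geq k^{-C}\mu^{-n}.
\]
So we can choose $n=O(\log k)$ such that $\gamma^n(Z_k(D(0,\frac12)))\subset D(1,r')$.
The $m^2$ maps
\[
\Theta_{j,l}=\beta\circ\gamma^n\circ Z_k\circ\theta_{j,l}:B\to D(c,r/8)
\]
are univalent, have disjoint images, and satisfy
\[
|\Theta_{j,l}'|\geq k^{-C}/m,\qquad h^{n+j+2}\circ\Theta_{j,l}=\mathrm{id}.
\]

\smallskip
\textbf{Step 3 (the limit set).} Keep $k$ fixed. As $\lambda\to1$, the maps
$f_\lambda^{n+j+2}\circ\Theta_{j,l}$ tend to the identity locally uniformly on $B$.
So for $\lambda$ near $1$, including $\lambda=1$, the iterate $f_\lambda^{n+j+2}$ has
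an inverse branch $\Theta_{j,l}^\lambda$ on $D(c,3r/4)$ that is close to
$\Theta_{j,l}$ and takes values in $\Theta_{j,l}(B)$. By the estimates of Cauchy and
Koebe, on the closed disk $B'$ of radius $r/2$ about $c$ we have
\[
\frac{k^{-C}}{m}|z-z'|\leq|\Theta^\lambda_{j,l}(z)-\Theta^\lambda_{j,l}(z')|
\leq\frac12|z-z'|.
\]
These $m^2$ contractions map $B'$ onto disjoint subsets of $B'$. Their limit set
therefore has dimension at least $\log(m^2)/\log(mk^C)$; see
\cite[Proposition 9.7]{Fal}. At a point of the limit set, a subsequence of the iterates
of $f_\lambda$ takes values in $B'$ and has derivatives tending to $\infty$. So the point
lies in $\Julia(f_\lambda)\setminus I(f_\lambda)$. Thus, for $\lambda$ near $1$,
\[
d(\lambda)\geq\frac{2\log m_k}{\log m_k+C\log k}.
\]
By Lemma \ref{params}, the right side tends to $2$ as $k\to\infty$.
\end{proof}

\section{The dimension is continuous}\label{cont}

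The next lemma is the usual stability argument for hyperbolic maps; compare \cite{EL}.

\begin{lem}\label{cont lem}
The function $d$ is continuous on $(0,1)$.
\end{lem}

\begin{proof}
Fix $\lambda_0\in(0,1)$ and put $w_0=i/3$. For complex $\lambda$ with $0<|\lambda|<1$,
the map $f_\lambda$ sends $D(0,\frac12)$ into $D(0,\frac14)$. So $w_0$ is not periodic
and is not in the orbit of $0$. The orbit of $\lambda_0$ under $f_{\lambda_0}$ is real
and enters $D(0,\frac14)$. Hence for all $\lambda$ in a small disk $U$ about $\lambda_0$,
the set
\[
O_\lambda=\bigcup_{n\geq0}f_\lambda^{-n}(w_0)
\]
contains neither singular value of $f_\lambda$.

If $v(\lambda)\in O_\lambda$ is holomorphic on $U$, then $v(\lambda)/\lambda$ omits $0$
and $1$, so it can be lifted by $h$ starting from any preimage. By induction, each point
of $O_{\lambda_0}$ continues to a holomorphic function on $U$ with values in $O_\lambda$.
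Lifts are unique and $w_0$ is not periodic, so we obtain a holomorphic motion of
$O_{\lambda_0}$ onto $O_\lambda$ that respects the dynamics. By S{\l}odkowski's theorem
\cite{Slod}, it extends to $K_\lambda$-quasiconformal maps $\chi_\lambda$ of the plane,
with $K_\lambda\to1$ as $\lambda\to\lambda_0$.

We claim that $\Julia(f_\lambda)$ is the set of accumulation points of $O_\lambda$ in
$\complex$. Since $w_0$ is not an exceptional value, $O_\lambda$ accumulates at each
point of the Julia set. An accumulation point in the Fatou set would lie in the basin
containing $w_0$. But all high iterates map a neighborhood of such a point into
$D(0,\frac14)$, and each set $f_\lambda^{-n}(w_0)$ is discrete. This proves the claim.

It follows that $\chi_\lambda$ maps $\Julia(f_{\lambda_0})$ onto $\Julia(f_\lambda)$, and
by continuity it is a conjugacy there. Being a homeomorphism of the plane, it preserves
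escaping orbits. Both $\chi_\lambda$ and its inverse are locally H\"older with exponent
$1/K_\lambda$, so $d(\lambda_0)/K_\lambda\leq d(\lambda)\leq K_\lambda d(\lambda_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{family}]
We saw in Section \ref{normalize} that $S(h)=\{0,1\}$ and $q(h)=q$. Part (1) is Lemma
\ref{disjoint}, and part (2) is Lemma \ref{escaping}. Part (3) follows from Lemmas
\ref{small}, \ref{two lem} and \ref{cont lem}, together with $d(\lambda)>1$, which is (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{pairs}]
By Theorem \ref{family} and (c), the function $d$ maps $(0,1]$ onto $(1,2]$. By (a),
\[
\dim\Julia(f_\lambda)=\max\{1+1/q,\ d(\lambda)\}.
\]
So every value listed in the corollary occurs, and (a)--(c) exclude all others. To obtain
a given dimension in $(1,2)$ in Theorem \ref{main}, take $q=\infty$; the required
parameter is less than $1$ because $d(1)=2$. For dimension $2$, take $q=1$ and any
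$\lambda<1$.
\end{proof}

Theorem \ref{family} shows that the dimension can equal $2$ somewhere on $M_h$ without
being constant on $M_h$. This corrects a remark at the end of \cite[Section 17]{AB}.

Our functions have an asymptotic value and critical points of unbounded multiplicity, and
the proof uses both features. We do not know whether Theorem \ref{main} holds for functions
with two critical values and no finite asymptotic value, or whether $d(\lambda)$ is monotone.

\section{A Julia set equal to the plane in every class}\label{last}

\begin{proof}[Proof of Theorem \ref{whole}]
Let $f$ have $n$ singular values. If $n=1$, then $e^z\in M_f$, and its Julia set is the
plane \cite{Mis}. So let $n\geq2$. We will find $g\in M_f$ that sends all of its singular
values to one non-critical fixed point.

Passing to an equivalent function, we may assume $S(f)=\{1,\dots,n\}$. Let $V$ be the set
of $v=(v_1,\dots,v_n)$ with $v_1=1$, $v_2=2$ and $|v_j-j|<\frac14$, and let
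$v^0=(1,\dots,n)$. The map
\[
\alpha_v(w)=w+\sum_j(v_j-j)\max\{0,1-2|w-j|\}
\]
is quasiconformal, sends $j$ to $v_j$, and is the identity for $|w|\geq n+1$. Its Beltrami
coefficient is holomorphic in $v$. By the Ahlfors--Bers theorem \cite{AhB} there are
quasiconformal maps $\beta_v$, depending holomorphically on $v$, such that
$F_v=\alpha_v\circ f\circ\beta_v^{-1}$ is entire. Let $\psi$ map the half-plane
$\Real u>\log(n+1)$ conformally onto a component of $\{|f|>n+1\}$, with $f\circ\psi=\exp$.
Then $\psi_v=\beta_v\circ\psi$ is univalent and holomorphic in $u$, it is holomorphic in
$v$, and $F_v\circ\psi_v=\exp$. For $j\geq1$ put
\[
Q_j(v,u)=1+\frac{\psi_v(u+2\pi ij)-\psi_v(u+2\pi i)}{\psi_v(u+4\pi i)-\psi_v(u+2\pi i)}.
\]
We claim that there are $v$, $u$ and $\nu$ with
\begin{equation}\label{system}
Q_j(v,u)=v_j\quad(1\leq j\leq n),\qquad Q_\nu(v,u)=e^u .
\end{equation}

By Koebe's distortion theorem, $Q_j(v,u)=j+O(1/\Real u)$ for each fixed $j$, uniformly in
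$v$. So there is a $C_1$ such that, for all large real $x$ and $\Real u\geq x/2$, the point
$(Q_1,\dots,Q_n)$ lies in
\[
V_x=\{v\in V:|v_j-j|\leq C_1/x\text{ for all }j\}.
\]
Let $\nu$ be the least index with $|Q_\nu(v^0,x)|\geq e^x$. It exists because the solutions
of $f=e^x$ are discrete, and $\nu\to\infty$ as $x\to\infty$. By univalence, $R=Q_\nu-1$
omits $0$ and $1$.

Fix $r>0$ and let $x\to\infty$. Koebe's $\frac14$-theorem gives
\[
\left|\frac{\psi_v'(u')}{\psi_v(u')-\psi_v(u'')}\right|\leq
\frac{4}{\min\{|u'-u''|,\ \Real u'-\log(n+1)\}}.
\]
Hence $\log(\psi_v(u')-\psi_v(u''))$ changes by $o(1)$ when $u'$ and $u''$ move a bounded
distance from $x+2\pi i\nu$ and $x+2\pi i$. The denominator of $Q_\nu$ is
$2\pi i\psi_v'(x)(1+o(1))$ for $|u-x|\leq r$. Using the minimality of $\nu$, we get
\[
\log|R(v^0,x)|=x+o(1),\qquad
\log R(v,u)=\log R(v,x)+o(1)\quad\text{for }|u-x|\leq r,
\]
uniformly in $v$. By Schottky's theorem, applied on complex lines through $v^0$, we have
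$\log|R(v,x)|=O(x)$ from above when all $|v_j-j|\leq\frac18$. The Borel--Carath\'eodory
inequality then gives
\[
|\log R(v,x)-\log R(v^0,x)|\leq Cx\max_j|v_j-j|\leq C_2\qquad\text{for }v\in V_x,
\]
where $C_2$ does not depend on $x$ or $r$.

Take $r=C_2+\pi+1$ and $x$ large. Then a continuous branch of $\log Q_\nu$ maps the compact
convex set $V_x\times\overline{D(x,r)}$ into $\overline{D(x,r)}$. By Brouwer's theorem, the map
\[
(v,u)\mapsto\big((Q_1,\dots,Q_n),\ \log Q_\nu\big)
\]
has a fixed point in this set. This proves (\ref{system}).

Let $A$ be the affine map with $A(Q_j(v,u))=\psi_v(u+2\pi ij)$ for all $j$, and put
$g=F_v\circ A\in M_f$. Then $S(g)=\{v_1,\dots,v_n\}$, and (\ref{system}) gives
\[
g(v_j)=e^u,\qquad g(e^u)=e^u,\qquad g'(e^u)\neq0 .
\]
So all singular orbits are finite and no critical point is periodic. This rules out
attracting basins, parabolic basins and Siegel disks; see \cite{Berg}. Functions in
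$\classS$ have no wandering domains or Baker domains \cite{EL}. Hence $\Julia(g)=\complex$.
\end{proof}

\end{document}
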